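# Counterexamples to the conjectures of Stanley and Herzog on the Stanley depth of monomial ideals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Duval, Goeckner, Klivans and Martin disproved Stanley's depth conjecture for quotient rings $S/I$. We disprove it for ideals: there is a squarefree monomial ideal with $\operatorname{sdepth} I<\operatorname{depth} I$, and it has the smallest possible projective dimension. We also disprove Herzog's conjecture $\operatorname{sdepth} I\ge \operatorname{sdepth} S/I$ and Katthän's conjecture $\operatorname{sdepth} S/I\ge \operatorname{depth} S/I-1$. All three inequalities fail over every field, by an amount linear in the number of variables. The two main constructions resemble Mapes's formula for coordinatizing a lattice, with finite sets or ideals as labels in place of monomials.

## 1. Introduction

Let $K$ be any field and $S=K[x_1,\dots,x_n]$. A *Stanley decomposition* of a finitely generated $\mathbb Z^n$-graded module $M$ is a finite vector space decomposition $M=\bigoplus_j u_jK[Z_j]$. Here $u_j$ is homogeneous, $Z_j$ is a set of variables, and $u_jK[Z_j]$ is free over $K[Z_j]$. The *Stanley depth* $\operatorname{sdepth}M$ is the maximum of $\min_j|Z_j|$ over all such decompositions. Stanley [St] conjectured in 1982 that $\operatorname{sdepth}M\ge\operatorname{depth}M$.

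### Previous results

Duval, Goeckner, Klivans and Martin [DGKM] found modules of the forms $S/I$ and $I/J$ with depth $4$ and Stanley depth $3$. Juhnke-Kubitzke and Venturello [JV] then found a counterexample $S/I$ coming from a balanced complex. None of these modules is an ideal. To my knowledge, the following three statements about monomial ideals $0\ne I\subsetneq S$ have remained open.

**(S) Stanley's conjecture for ideals:** $\operatorname{sdepth}I\ge\operatorname{depth}I$. Soleyman Jahan proved this for ideals with linear quotients (see [SF, §2.2]). Katthän [Ka1] proved it when $I$ has at most seven generators, and when $\operatorname{pd}I\le1$.

**(H) Herzog's conjecture** [He]: $\operatorname{sdepth}I\ge\operatorname{sdepth}S/I$. The strict inequality is known in three variables (Cimpoeaş [Ci]) and for squarefree ideals in at most seven variables (Keller and Young [KY]).

**(K) Katthän's conjecture** ([Ka2], [DGKM, §3.2]): $\operatorname{sdepth}S/I\ge\operatorname{depth}S/I-1$.

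### New results

All three statements are false.

**Theorem A.** There is a squarefree monomial ideal $I$ in $240$ variables such that $S/I$ is Cohen–Macaulay of codimension $3$ and
$$\operatorname{sdepth}I=237<238=\operatorname{depth}I .$$

Here $\operatorname{pd}I=2$, which is the least possible by [Ka1, Corollary 7.2].

**Theorem B.** For every $k\ge3$ there is a squarefree monomial ideal $I$ in $126(4k-1)$ variables with
$$\operatorname{sdepth}S/I-\operatorname{sdepth}I\ge k-2 .$$

**Theorem C.** There is a constant $c$ such that the following hold for every $N\ge1$.

1. Some squarefree monomial ideal $I$ in $cN$ variables has $\operatorname{depth}I-\operatorname{sdepth}I\ge N/50$.
2. Some squarefree monomial ideal $I$ in $16N$ variables, with $S/I$ Cohen–Macaulay, has $\operatorname{depth}S/I-\operatorname{sdepth}S/I\ge N/228$.

None of these differences can exceed $n$, so linear growth is the best possible order. I have not optimized the constants. The proofs need no computer calculation.

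Katthän also conjectured that the Betti poset of $I$ determines $n-\operatorname{sdepth}I$ and $n-\operatorname{sdepth}S/I$. He showed that the first assertion implies (S) and the second implies (K) [Ka2, Theorem 3.1 and its proof]. Hence:

**Corollary D.** Both parts of Katthän's Betti poset conjecture are false.

### Method and credit

Extending work of Phan [Ph], Mapes [Ma, §3] builds a monomial ideal with a prescribed lcm-lattice. She labels lattice elements $p$, including all meet-irreducible ones, by monomials $m_p$, and assigns to each atom $v$ the generator
$$x(v)=\prod_{p\not\ge v}m_p. \tag{1}$$
The construction rests on the identity
$$\{p:p\not\ge v\vee w\}=\{p:p\not\ge v\}\cup\{p:p\not\ge w\}.$$

Our constructions resemble (1), with other kinds of labels. In Section 3 the labels are finite sets and the product is Cartesian. This glues many copies of a complex along a subcomplex that need not be induced, which the gluing theorem of [DGKM] does not allow. In Section 5 the labels are squarefree Veronese ideals.

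Several ideas are borrowed.

- The pigeonhole argument over many glued copies comes from [DGKM]. Our six-vertex complex is obtained by dualizing the relative complex in [DGKM, Remark 3.6].
- The glued complex is a variant of Davis's "basic construction", and the splitting in Lemma 2 is modelled on his computation of its homology [Da, Chapters 5 and 8].
- Lemma 3 is a fooling-set argument, and Section 5 is a gadget composition. Both techniques come from complexity theory.

The numbers $\operatorname{pd}I$, $n-\operatorname{sdepth}I$ and $n-\operatorname{sdepth}S/I$ depend only on the lcm-lattice [GPW, IKM]. So every coordinatization of the lcm-lattice of one of our ideals is a counterexample with the same gap.

## 2. Preliminaries

Let $V$ be an $n$-element set indexing the variables, and write $x^F=\prod_{v\in F}x_v$. An *interval* is a family $[B,G]=\{F:B\subseteq F\subseteq G\}$ with $B\subseteq G\subseteq V$. Its *bottom* is $B$ and its *top* is $G$. For a nonempty family $\mathcal F\subseteq2^V$, let $s(\mathcal F)$ be the least $s$ such that $\mathcal F$ has a partition into intervals whose bottoms all have size at most $s$.

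For a nonempty simplicial complex $X\subsetneq 2^V$, put
$$I(X)=(x^{V\setminus F}:F\in X).$$
Then $x^{V\setminus F}\in I(X)$ if and only if $F\in X$. The minimal primes of $I(X)$ are the ideals $(x_v:v\in F)$ with $F$ a minimal nonface of $X$.

We use the following theorem of Herzog, Vladoiu and Zheng [HVZ, §2]. For squarefree monomial ideals $J\subsetneq I\subseteq S$, the Stanley depth of $I/J$ is the largest $d$ such that $\{F:x^F\in I\setminus J\}$ has a partition into intervals whose tops all have size at least $d$. Taking complements gives
$$\operatorname{sdepth}I(X)=n-s(X),\qquad \operatorname{sdepth}S/I(X)=n-s(2^V\setminus X). \tag{2}$$

All homology has coefficients in $K$. Call $X$ *$p$-Leray* if $\tilde H_j(\operatorname{lk}_XF)=0$ for all $F\in X$ and all $j\ge p$. By Hochster's formula [MS, Theorem 1.34 and Corollary 1.40], the only possibly nonzero multigraded Betti numbers of $I(X)$ are
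$$\beta_{i,V\setminus F}(I(X))=\dim\tilde H_{i-1}(\operatorname{lk}_XF),\qquad F\in X.$$
Together with the Auslander–Buchsbaum formula, this gives
$$X\text{ is $p$-Leray}\iff\operatorname{pd}I(X)\le p\iff\operatorname{depth}I(X)\ge n-p. \tag{3}$$

**Lemma 1.** Let $F_1,\dots,F_q$ be the facets of $X$. If each ideal $Q_j=(x^{F_j\setminus F_i}:i<j)$ can be generated by at most $p$ monomials, then $X$ is $p$-Leray.

*Proof.* Adding the generators $x^{V\setminus F_j}$ one at a time gives a filtration of $I(X)$ whose quotients are shifts of the modules $S/Q_j$. Each has projective dimension at most $p$, by the Taylor resolution. Now apply (3). ∎

## 3. Labelling by finite sets

Let $\Delta$ be a simplicial complex with vertex set $V_0$. Choose subsets $W_1,\dots,W_r\subseteq V_0$, and label each $W_i$ by a nonempty finite set $A_i$. For $F\subseteq V_0$ put
$$D(F)=\{i:F\not\subseteq W_i\}=\bigcup_{v\in F}D(v), \tag{4}$$
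where $D(v)$ means $D(\{v\})$.

Replace each vertex $v$ by the set $\prod_{i\in D(v)}A_i$. The new vertex set is
$$V=\Big\{(v,\gamma):v\in V_0,\ \gamma\in\prod_{i\in D(v)}A_i\Big\}.$$
For $\alpha\in A=A_1\times\dots\times A_r$ and $F\in\Delta$, define
$$F^\alpha=\{(v,\alpha|_{D(v)}):v\in F\},\qquad \Delta^\alpha=\{F^\alpha:F\in\Delta\},\qquad X=\bigcup_{\alpha\in A}\Delta^\alpha .$$
Each $\Delta^\alpha$ is a copy of $\Delta$, and $X$ is a simplicial complex on $V$. By (4),
$$F^\alpha\subseteq G^\beta\iff F\subseteq G\ \text{ and }\ \alpha|_{D(F)}=\beta|_{D(F)}. \tag{5}$$
In particular, $F$ has exactly $\prod_{i\in D(F)}|A_i|$ distinct lifts $F^\alpha$.

For $T\subseteq[r]$, let
$$\Delta_T=\{F\in\Delta:F\subseteq W_i\text{ for some }i\in T\}=\{F\in\Delta:T\not\subseteq D(F)\}.$$
Thus $\Delta_\varnothing$ has no faces, and its augmented chain complex is zero.

**Lemma 2.** Suppose that $\Delta$ is $p$-Leray and that $\Delta_T$ is $(p-1)$-Leray for every nonempty $T\subseteq[r]$. Then $X$ is $p$-Leray.

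*Proof.* Orient all faces using a fixed order on $V_0$, and fix a face $F^\alpha$. By (5), the faces of $X$ containing $F^\alpha$ correspond to pairs $(G,\gamma)$ with $F\subseteq G\in\Delta$ and $\gamma\in\prod_{i\in D(G)\setminus D(F)}A_i$. So the augmented chain complex of $\operatorname{lk}_XF^\alpha$ is
$$\bigoplus_{F\subseteq G\in\Delta}\ [G\setminus F]\otimes\bigotimes_{i\in D(G)\setminus D(F)}KA_i ,$$
where $KA_i$ is the vector space with basis $A_i$.

Let $\varepsilon:KA_i\to K$ send each basis element to $1$. The term of the boundary map that deletes $v$ from $G$ carries the usual sign. It applies $\varepsilon$ to the factors with $i\in D(G)\setminus D(G\setminus v)$, and the identity to the other factors.

Choose $c_i\in A_i$ and write $KA_i=Kc_i\oplus E_i$ with $E_i=\ker\varepsilon$. For each $T\subseteq[r]\setminus D(F)$, collect the summands that have $E_i$ in the positions $i\in T$ and $Kc_i$ in all other positions.

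Such a summand occurs for $G$ exactly when $T\subseteq D(G)$, that is, when $G\notin\Delta_T$. Deleting $v$ kills it if $G\setminus v\in\Delta_T$. Otherwise deleting $v$ maps it, by the signed identity, to the summand for $G\setminus v$ with the same $T$. So the chain complex splits as a direct sum over $T$, and
$$\tilde H_j(\operatorname{lk}_XF^\alpha)\cong\bigoplus_{T\subseteq[r]\setminus D(F)}\tilde H_j(\operatorname{lk}_\Delta F,\operatorname{lk}_{\Delta_T}F)\otimes\bigotimes_{i\in T}E_i .$$

Let $j\ge p$. The term for $T=\varnothing$ is $\tilde H_j(\operatorname{lk}_\Delta F)=0$. For $T\ne\varnothing$ we have $F\in\Delta_T$. In the long exact sequence of the pair, the relative group lies between $\tilde H_j(\operatorname{lk}_\Delta F)=0$ and $\tilde H_{j-1}(\operatorname{lk}_{\Delta_T}F)=0$, so it vanishes too. ∎

## 4. Proof of Theorem A

### The complex

Let $V_0=\{1,\dots,6\}$, and let $\Delta$ have the facets
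$$1346,\quad1345,\quad1456,\quad2346,\quad1236 .$$
Take
$$W_1=123,\qquad W_2=2345,\qquad W_3=456,\qquad |A_1|=|A_2|=|A_3|=m.$$
Let $X_m$ be the complex constructed in Section 3. It is a union of $m^3$ copies of $\Delta$. We have
$$D(1)=\{2,3\},\quad D(2)=D(3)=\{3\},\quad D(4)=D(5)=\{1\},\quad D(6)=\{1,2\},$$
so $X_m$ has $2m^2+4m$ vertices.

For the given order of the facets of $\Delta$, the ideals $Q_2,\dots,Q_5$ of Lemma 1 are
$$(x_5),\quad(x_5,x_6),\quad(x_2),\quad(x_1,x_2).$$
So $\Delta$ is $2$-Leray.

The subcomplexes induced on $W_1$, $W_2$, $W_3$ have facet sets $\{123\}$, $\{234,345\}$, $\{456\}$. Hence, for $T\neq\varnothing$, the facets of $\Delta_T$ form a subsequence of $123,234,345,456$. In any such subsequence $F_j\setminus F_{j-1}\subseteq F_j\setminus F_i$ for $i<j$, so each $Q_j$ is principal. Thus $\Delta_T$ is $1$-Leray. By Lemma 2,
$$X_m\text{ is $2$-Leray.} \tag{6}$$

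### Private, shared and marked faces

Call a face $F\in\Delta$ *private* if $D(F)=\{1,2,3\}$, and *shared* otherwise. The private faces are:

- five edges: $14,\ 15,\ 16,\ 26,\ 36$;
- ten triangles: $126,\ 134,\ 135,\ 136,\ 145,\ 146,\ 156,\ 236,\ 246,\ 346$;
- the five facets.

Every private face contains a private edge. There are $20$ shared faces, namely the subsets of $123$, $234$, $345$ and $456$. The shared faces of size at most two have the following numbers of lifts.

| Shared faces | Lifts of each |
|---|---|
| $\varnothing$ | $1$ |
| $2,\ 3,\ 4,\ 5,\ 23,\ 45$ | $m$ |
| $1,\ 6,\ 12,\ 13,\ 24,\ 34,\ 35,\ 46,\ 56$ | $m^2$ |

Call the following six private faces *marked*:
$$134,\quad135,\quad246,\quad346,\quad1236,\quad1456 .$$
We also use the words private, shared and marked for the lifts of these faces. By the table, $X_m$ has $(3m+1)^2$ shared faces of size at most two.

**Lemma 3.** Let $[B,G]\subseteq X_m$ be an interval containing a marked face of $\Delta^\alpha$. Then $[B,G]$ is contained in $\Delta^\alpha$ and in no other copy. If $B$ is private, then $[B,G]$ contains only one marked face.

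*Proof.* The top $G$ contains a private face of $\Delta^\alpha$. By (5), it lies in $\Delta^\alpha$ and in no other copy. So we may work in $\Delta$.

If $B$ is private, then all members of the interval contain a common private edge. Each private edge lies in exactly two marked faces:

| Private edge | Marked faces containing it | Their union |
|---|---|---|
| $14$ | $134,\ 1456$ | $13456$ |
| $15$ | $135,\ 1456$ | $13456$ |
| $16$ | $1236,\ 1456$ | $123456$ |
| $26$ | $246,\ 1236$ | $12346$ |
| $36$ | $346,\ 1236$ | $12346$ |

Each union has at least five elements, while $|G|\le4$. ∎

### The ideal

Take $m=10$, so that $n=240$. Let $X^+$ be $X_{10}$ together with all two-element subsets of its vertex set, and let $I=I(X^+)$.

*Depth.* Adding these edges does not change the homology of any link in degrees $\ge2$, and the link of each new edge is $\{\varnothing\}$. So $X^+$ is $2$-Leray by (6), and $\operatorname{pd}S/I\le3$. Every nonface of $X^+$ has at least three elements, so $\operatorname{ht}I\ge3$. Hence $S/I$ is Cohen–Macaulay of codimension $3$, and $\operatorname{depth}I=238$.

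*Stanley depth.* Suppose $X^+$ has an interval partition in which all bottoms have size at most two. Fix $\alpha$, and consider the intervals that contain the six marked faces of $\Delta^\alpha$. Their tops have size at least three, so these intervals lie in $X_{10}$ and Lemma 3 applies.

If all their bottoms were private, they would be six distinct intervals. Their bottoms would then be six distinct private edges of $\Delta^\alpha$, but there are only five. So one of these intervals has a shared bottom.

By Lemma 3, different $\alpha$ give different intervals, and therefore different bottoms. This produces $m^3=1000$ distinct shared faces of size at most two. There are only $(3m+1)^2=961$, a contradiction. Hence $s(X^+)\ge3$.

For the reverse inequality, take in every copy the intervals
$$[134,1346],\quad[135,1345],\quad[156,1456],\quad[246,2346],\quad[126,1236].$$
They consist of private faces and are pairwise disjoint. Every remaining face has size at most three and can be an interval by itself. So $s(X^+)=3$, and $\operatorname{sdepth}I=237$ by (2). ∎

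## 5. Proof of Theorem B

### The ideal

Let $\Lambda$ be the complex on $\Omega=\{a,b,1,2,3,4\}$ with facets
$$a,\quad b,\quad12,\quad13,\quad14,\quad23,\quad24 .$$
We use two properties of $\Lambda$. First, $a$ and $b$ are isolated vertices. Second, the $52$ nonfaces of $\Lambda$ are partitioned by the intervals
$$
\begin{gathered}
{}[ab,ab1234],\qquad[34,1234],\qquad[123,a123],\qquad[124,b124],\\
[a4,a1234],\qquad[a1,a12],\qquad[a2,a23],\qquad[a3,a13],\\
[b3,b1234],\qquad[b1,b12],\qquad[b2,b24],\qquad[b4,b14].
\end{gathered} \tag{7}
$$
To check this, sort the nonfaces by their intersection with $\{a,b\}$. Every interval $[P,Q]$ in (7) has $P\ne Q$ and $|P|\le3$.

Put $\ell=4k-1$. Let $V$ be the disjoint union of six blocks $V_i$ ($i\in\Omega$), each of size $21\ell$, so that $n=126\ell$. Define the *type* of a set $\rho\subseteq V$ to be
$$\tau(\rho)=\{i\in\Omega:|\rho\cap V_i|>\ell\}.$$
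Let $X$ be the simplicial complex $\{\rho\subseteq V:\tau(\rho)\in\Lambda\}$, and let $I=I(X)$.

Explicitly, let $J_i$ be generated by all squarefree monomials of degree $20\ell$ in the variables of $V_i$. Then
$$I=\sum_{F\text{ facet of }\Lambda}\ \prod_{i\notin F}J_i .$$
This is formula (1) for the lattice $\Lambda\cup\{\Omega\}$ under reverse inclusion, with the meet-irreducible element $\{i\}$ labelled by the ideal $J_i$.

By (2), Theorem B follows from the next two lemmas.

**Lemma 4.** $s(2^V\setminus X)\le5\ell+3$.

*Proof.* By (7), it suffices to partition the family $\{\rho:\tau(\rho)\in[P,Q]\}$ for each listed interval $[P,Q]$. This family is a product over the six blocks, and we partition each factor.

- For $i\in P$, the factor consists of the subsets of $V_i$ of size greater than $\ell$. Order $V_i$ and group these subsets by their $\ell+1$ smallest elements. The groups are intervals with bottoms of size $\ell+1$.
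- For $i\in Q\setminus P$, the factor is the single interval $[\varnothing,V_i]$.
- For $i\notin Q$, the factor consists of the subsets of size at most $\ell$. Partition it into one-element intervals.

A product of intervals is an interval. The resulting bottoms have size at most
$$(\ell+1)|P|+\ell(6-|Q|)=\ell\,(6-|Q\setminus P|)+|P|\le5\ell+3. \qquad∎$$

**Lemma 5.** $s(X)\ge5\ell+k+1$.

*Proof.* Suppose $X$ has an interval partition in which all bottoms have size at most $5\ell+k$.

Choose $\ell$-element subsets $\sigma_i\subseteq V_i$ independently and uniformly at random, and let $\sigma=\bigcup_i\sigma_i$. Then choose $v_a\in V_a\setminus\sigma_a$ and $v_b\in V_b\setminus\sigma_b$ uniformly. The sets $\sigma$, $\sigma\cup\{v_a\}$ and $\sigma\cup\{v_b\}$ have types $\varnothing$, $\{a\}$ and $\{b\}$, so all three lie in $X$. We claim that
$$\Pr\big[\sigma\text{ and }\sigma\cup\{v_a\}\text{ lie in different intervals}\big]<\tfrac12. \tag{8}$$

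Let $\rho=\sigma\cup\{v_a\}$, and let $[B,G]$ be the interval containing $\rho$. The type of $G$ is a face of $\Lambda$ containing $a$, so it equals $\{a\}$. Therefore
$$G\cap V_j=\sigma_j\qquad\text{for all }j\ne a. \tag{9}$$

Call a block $j\ne a$ *bad* if $B\cap V_j\ne\sigma_j$. To bound the probability of this, fix $\rho\setminus V_j$ and let $\sigma_j$ vary. By (9), different choices of $\sigma_j$ give different intervals. For each choice that makes $j$ bad, pick $w\in\sigma_j\setminus B$. Then $\rho\setminus\{w\}$ lies in the same interval as $\rho$. The intervals are disjoint, so the $(\ell-1)$-element sets $\sigma_j\setminus\{w\}$ obtained in this way are distinct. Hence
$$\Pr[j\text{ is bad}]\le\binom{21\ell}{\ell-1}\Big/\binom{21\ell}{\ell}=\frac{\ell}{20\ell+1}<\frac1{20}.$$
So the probability that any of the five blocks $j\ne a$ is bad is less than $1/4$.

Now condition on a value of $\rho$ for which no block is bad. This determines $B$. It has exactly $5\ell$ elements outside $V_a$, so $|B\cap V_a|\le k$. Given $\rho$, the element $v_a$ is uniform among the $\ell+1=4k$ elements of $\rho\cap V_a$. So $v_a\in B$ with conditional probability at most $1/4$.

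Altogether $\Pr[v_a\in B]<1/2$. Whenever $v_a\notin B$, we have $\sigma\in[B,G]$. This proves (8).

The same argument applies to $b$. So with positive probability $\sigma$, $\sigma\cup\{v_a\}$ and $\sigma\cup\{v_b\}$ all lie in one interval. The type of the top of that interval contains $\{a,b\}$, which is not a face of $\Lambda$. This is a contradiction. ∎

Combining the two lemmas with (2) gives
$$\operatorname{sdepth}S/I-\operatorname{sdepth}I=s(X)-s(2^V\setminus X)\ge k-2,$$
which proves Theorem B. ∎

## 6. Proof of Theorem C

Katthän [Ka2] raised the idea of amplifying a counterexample by tensor products. He noted that this does not work directly, because Stanley depth is only superadditive. Counting and averaging get around this difficulty.

We identify the faces of an $N$-fold join $Y^{*N}$ with $N$-tuples of faces of $Y$. Its intervals are then exactly the products of $N$ intervals of $Y$.

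### Part 1: ideals

Let $X=X_m$ be the complex of Section 4 with $m=10^6$, and put $c=2m^2+4m$. The ideal $I=I(X^{*N})$ is the tensor product over $K$ of $N$ copies of $I(X)$ in disjoint sets of variables. So $\operatorname{pd}I\le2N$ by (3) and (6).

For $B\in X$, put $\omega(B)=1$ if $B$ is private and $\omega(B)=6$ if $B$ is shared. By Lemma 3, an interval of $X$ with bottom $B$ contains at most $\omega(B)$ marked faces.

Let $t=1/20$. Each of the $20$ shared faces of $\Delta$ has at most $m^2$ lifts, so
$$\sum_{B\in X}\omega(B)\,t^{|B|}\le m^3(5t^2+10t^3+5t^4)+120m^2=m^3t^2\Big(5.5125+\frac{48000}{m}\Big)\le5.6\,m^3t^2 .$$

Take an interval partition of $X^{*N}$ whose bottoms have size at most $s=s(X^{*N})$. Its intervals have distinct bottoms $(B_1,\dots,B_N)$, and they cover all $(6m^3)^N$ tuples of marked faces. For each bottom we have $t^{|B_1|+\dots+|B_N|-s}\ge1$. Therefore
$$(6m^3)^N\le\sum_{\text{bottoms}}\ \prod_{j=1}^N\omega(B_j)\le t^{-s}\Big(\sum_{B\in X}\omega(B)\,t^{|B|}\Big)^N\le t^{2N-s}\,(5.6\,m^3)^N .$$
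Thus $20^{\,s-2N}\ge(15/14)^N$. Since $(15/14)^{50}>20$, we conclude that
$$\operatorname{depth}I-\operatorname{sdepth}I=s-\operatorname{pd}I\ge s-2N\ge N/50 .$$

### Part 2: quotient rings

By [DGKM, Theorem 3.5 and Remark 3.7], there is a constructible three-dimensional complex $\Sigma$ with $f$-vector $(1,16,71,98,42)$ that is not partitionable. So $\Sigma$ is Cohen–Macaulay over every field and has $228$ faces. Non-partitionability means that every interval partition of $\Sigma$ has an interval whose top has size at most three.

Let $S/I$ be the Stanley–Reisner ring of $\Sigma^{*N}$. It is a quotient of a polynomial ring in $16N$ variables and is Cohen–Macaulay of depth $4N$.

Take any interval partition of $\Sigma^{*N}$. Choose a face $(F_1,\dots,F_N)$ uniformly at random, and let $(G_1,\dots,G_N)$ be the top of its interval.

Fix $j$ and all $F_i$ with $i\ne j$. The tuples with these fixed entries form a copy of $\Sigma$. The $j$-th factors of the intervals that meet this copy form an interval partition of $\Sigma$. So $|G_j|\le3$ for at least one of the $228$ values of $F_j$, and $|G_j|\le4$ for all of them. Hence $\mathbb E|G_j|\le4-1/228$.

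Summing over $j$ shows that some interval has a top of size at most $4N-N/228$. By the theorem of [HVZ] stated in Section 2,
$$\operatorname{sdepth}S/I\le4N-N/228 . \qquad∎$$

These results leave open whether $n-\operatorname{sdepth}I$ is bounded by some function of $\operatorname{pd}I$ alone.
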